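\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title{A Mordell--Weil theorem for self-maps of proper varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{ques}{Question}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\maketitle

Consider a self-morphism $f$ of a variety $X$ over a field $K$. By an \emph{orbit} we mean a two-sided sequence $(x_n)_{n\in\Z}$ with $f(x_n)=x_{n+1}$. For an extension $L$ of $K$, let $X_f(L)$ be the set of points lying on an orbit contained in $X(L)$. It is the largest subset of $X(L)$ which $f$ maps onto itself. For multiplication by $m\geq2$ on an abelian variety over a number field, this is the group of infinitely $m$-divisible points, and it is finite by the Mordell--Weil theorem. Fakhruddin proposed the following as the analogue of that theorem for arbitrary self-maps.

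\begin{conj}[{\cite[Conjecture 1]{F}}]
If $X$ is proper, $K$ is finitely generated over $\Q$, and $f$ permutes a Zariski dense subset of $X(K)$, then $f$ is an automorphism.
\end{conj}

We prove this conjecture in full, with no hypothesis on the singularities of $X$ and without assuming projectivity. The main step is a structure theorem for non-invertible self-maps of proper varieties of any dimension.

\section{Finitely generated fields}

\begin{thm}\label{thm:main}
Let $K$ be a finitely generated field of characteristic zero, $f$ a self-morphism of a proper $K$-variety $X$, and $e\geq1$. There is a reduced closed subscheme $\Sigma\subset X$ such that $f$ restricts to an automorphism of $\Sigma$ and
\[ X_f(L)=\Sigma(L)\qquad\text{whenever }[L:K]\leq e. \]
\end{thm}

Under the hypothesis of the conjecture we get $\Sigma=X$, so the conjecture follows. If $f$ is finite then $X_f(L)=\bigcap_nf^n(X(L))$ by K\"onig's lemma, and we obtain:

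\begin{cor}
If $f$ is finite of degree greater than one, then every $x\in X(K)$ outside a fixed proper closed subset has only finitely many iterated preimages in $X(K)$.
\end{cor}

The cases of projective space and of abelian varieties are noted in \cite{F}. The first rests on Northcott's height argument \cite{Nor}, which applies whenever $f$ expands an ample class. The case of a dense set of periodic points follows from the bound on periods proved in \cite{F}. In general heights may grow exponentially along a backward orbit, and there is no group law to appeal to. We shall show that the two classical arguments nevertheless suffice, because one of them always applies to a factor of $f$.

Let $g$ be a dominant rational self-map of a smooth projective variety $Z$ of dimension $z>0$, and let $A$ be ample. We say that $g$ has \emph{large topological degree} if
\[ \deg g>\lim_{n\to\infty}\big((g^{n*}A)^{z-1}\cdot A\big)^{1/n}, \]
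the intersection numbers being computed on the graph of $g^n$.

\begin{thm}\label{thm:str}
Let $f$ be a surjective self-morphism of degree greater than one of a proper complex variety $X$. Assume that no iterate of $f$ fixes a nonconstant rational function. Then there are a finite cover $X'\to X$, a self-morphism $f'$ of $X'$ lifting an iterate of $f$, a dominant rational self-map $g$ of a variety $Z$, and a nonconstant map $\psi:X'\dra Z$ with $\psi f'=g\psi$, such that one of the following holds.

(a) $Z$ is smooth and projective, $\psi$ is dominant, and $g$ has large topological degree.

(b) $Z$ is an abelian variety or a torus, and $g$ is a group endomorphism killed by a monic polynomial in $\Z[t]$ none of whose roots is zero or an algebraic unit.
\end{thm}

The closest earlier results that we know concern smooth projective varieties. Nakayama and Zhang \cite{NZ} described \'etale endomorphisms assuming the good minimal model conjecture, and Meng and Zhang \cite{MZ} studied endomorphisms of threefolds. Our proof, given in Sections 2--4, uses foliations and fundamental groups in place of the minimal model program.

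In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:str}. We say that an orbit in $X(\overline K)$ has \emph{degree at most $e$} if all its points do. It is then defined over a single field of degree at most $e$, since $K(x_{n+1})\subset K(x_n)$. The next lemma adapts the $p$-adic interpolation of \cite{BGT,Poo} to such orbits.

\begin{lem}\label{lem:padic}
Given $X,f,K,e$ as in Theorem \ref{thm:main}, there is $N_0\geq1$ with the following property. For every multiple $N$ of $N_0$, every orbit of degree at most $e$ and every closed $Y\subset X_{\overline K}$, the set $\{n\in\Z: x_{Nn}\in Y\}$ is finite or equal to $\Z$.
\end{lem}

\begin{proof}
Spread out $X$ and $f$ to a proper scheme $\mathcal X$ over a finitely generated subring of $K$, and embed $K$ in $\Q_p$, with $p$ odd, so that this ring lands in $\Z_p$ \cite{Cas}. Let $\cO$ be the ring of integers in the compositum of the finitely many extensions of $\Q_p$ of degree at most $e$. Our orbits lie in $\mathcal X(\cO)$. The set $\mathcal X(\cO/p^2)$ is finite, so after replacing $f$ by an iterate independent of the orbit we have $x_n\equiv x_0\bmod p^2$ for all $n\in\Z$.

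Take an affine chart containing $x_0$, from a fixed finite cover, with coordinates $t_1,\dots,t_r$ translated so as to vanish at $x_0$. Lift the $f^*t_i$ from the completed local ring to $F\in\cO[[t]]^r$. Then $F(0)\equiv0\bmod p^2$. Put $G(y)=F(py)/p$ and $y_n=t(x_n)/p$. The components of $G$ lie in the Tate algebra $\cO\langle y\rangle$, we have $G(y_n)=y_{n+1}$, and $G$ is linear modulo $p$. Since $M_r(\cO/p)$ is finite, a further iterate independent of the orbit satisfies $G\circ G\equiv G\bmod p$.

Let $V$ be the module of sequences $(h(y_n))_{n\in\Z}$ with $h\in\cO\langle y\rangle$, and let $\sigma$ be the shift. Then $\sigma(\sigma-1)V\subset pV$. As the sequences are two-sided, it follows that $(\sigma-1)^ku$ takes its values in $p^k\cO$ for all $u\in V$. Hence
\[ u(n)=\sum_{k\geq0}\binom nk\big((\sigma-1)^ku\big)(0)\qquad(n\in\Z), \]
and the right side is a power series in $n$ converging on $\Z_p$. Now apply Strassmann's theorem to the equations of $Y$.
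\end{proof}

\begin{prop}\label{prop:deg}
Suppose in addition that $X$ is geometrically integral, and that the points lying on orbits of degree at most $e$ are Zariski dense. Then $\deg f=1$.
\end{prop}

\begin{proof}
Suppose $\deg f>1$. The density hypothesis, for some $e$, survives when we replace $f$ by an iterate, $K$ by a finitely generated extension, or $(X,f)$ by a finite cover with a lift of $f$. For the last operation, orbits lift because an inverse limit of nonempty finite sets is nonempty.

The functions in $\overline K(X)$ fixed by some iterate of $f$ form a finitely generated extension of $\overline K$, algebraically closed in $\overline K(X)$. So we may assume that all iterates of $f$ have the same fixed field $k$ in $K(X)$, and that $k$ is algebraically closed in $K(X)$. The closure of the image of $\Spec K(X)\to X\times_K\Spec k$ is a proper, geometrically integral $k$-variety with function field $K(X)$, preserved by $f$.

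Embed $k$ in $\C$. No new invariant functions appear over $\C$. Indeed, the ideal of denominators in $K(X)\otimes_k\C$ of a function fixed by $f^n$ is stable under $f^n$. A shortest nonzero tensor in it, scaled to have one coefficient equal to $1$, is fixed by $f^n$ and so lies in $\C$. Thus the function lies in $K(X)\otimes_k\C$, and hence in $\C$.

We may therefore apply Theorem \ref{thm:str}. The objects it provides are defined over a finitely generated extension $k'$ of $k$, over which we take the torus, if there is one, to be split. Adjoining a transcendence basis to $K$, we may assume that $k'/k$ is finite. Replace $X$ by its normalization in $k'(X')$ and $f$ by $f'$. Spread out $Z$ and $g$ to a family $\mathcal Z\to B$, where $K(B)=k'$; in case (b) it is an abelian scheme or a split torus. We get $\Psi:X\dra\mathcal Z$ with $\Psi f=g\Psi$, where $g$ acts over $B$.

Choose $N$ as in Lemma \ref{lem:padic}. In case (a) take it so large that $g^{N*}A-2A$ is big on the graph of $g^N$, as we may by Siu's inequality \cite[2.2.15]{Laz}. A nonzero section of a multiple of this divisor gives a dense open subset of $\mathcal Z$ on which $g^N$ is defined and
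\begin{equation}\label{eq:height}
h(g^Nz)\geq2h(z)-c_b\qquad(z\in\mathcal Z_b).
\end{equation}
Here $h$ is the height attached to $A$ over a finitely generated field, which has the Northcott property \cite{Mor}, and $c_b$ depends only on the fibre. Let $Y\subsetneq X$ be closed and such that $\Psi$ is defined off $Y$ and, in case (a), takes values there in this open set.

Take an orbit of degree at most $e$, defined over $L$, with $x_0,x_N\notin Y$. By Lemma \ref{lem:padic}, $x_{Nn}\notin Y$ for all $n\leq n_0$. For these $n$ the points $z_n=\Psi(x_{Nn})$ lie in one fibre $\mathcal Z_b(L)$ and satisfy $g^Nz_{n-1}=z_n$. We claim that they form a finite set.

In case (a) their heights are bounded by \eqref{eq:height}. In case (b) the group $\mathcal Z_b(L)$ has finite torsion and is free modulo torsion. For abelian varieties this follows from the Mordell--Weil--N\'eron theorem, and for tori from the corresponding fact for $L^\times$. Modulo torsion, $g$ is injective and the $z_n$ span a $g$-stable $\Q$-vector space of finite dimension. This space meets our free group in a lattice $\Lambda$, and the $z_n$ lie in $\bigcap_jg^j\Lambda$. Now $g$ is bijective on this intersection, so its eigenvalues there are units. The intersection is therefore zero and the $z_n$ are torsion. This proves the claim.

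Some value $z$ thus occurs infinitely often. Lemma \ref{lem:padic}, applied to the closure of $\Psi^{-1}(z)$, gives $\Psi(x_0)=z=\Psi(x_N)$. The points $x_0$ in question are dense, so $g^N\psi=\psi$. In case (a) this contradicts $\deg g>1$. In case (b) it forces $\psi$ to be constant, since $g^N-1$ has finite kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be the reduced closure of the union of the orbits of degree at most $e$. It suffices to show that $f|_\Sigma$ is an automorphism. We have $f(\Sigma)=\Sigma$, so an iterate $f^m$ maps each geometric component onto itself. If $x_0$ lies on only one component, then all the $x_{mn}$ lie on that component. Proposition \ref{prop:deg} now shows that $f^m$ is birational on each component.

On the normalization $\Sigma^\nu$ the map $f^m$ contracts no divisor, by Lemma \ref{lem:proper} below, so it is injective outside codimension two. By Kaliman's theorem \cite{Kal}, such an endomorphism of a complete variety in characteristic zero is an automorphism. Hence $f|_\Sigma$ is finite, and
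\[ \cO_\Sigma\subset f_*\cO_\Sigma\subset f^2_*\cO_\Sigma\subset\cdots \]
is a chain of coherent subsheaves of the direct image of $\cO_{\Sigma^\nu}$. The chain stabilizes and $f^n_*$ is faithful and exact, so $\cO_\Sigma=f_*\cO_\Sigma$.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} is false over $\Q_p$. For odd $p$, multiplication by $2$ on an elliptic curve permutes an open subgroup of its $\Q_p$-points.
\end{rem}

\section{Maps which are finite in codimension one}

From now on the ground field is $\C$. We prove Theorem \ref{thm:str} for a class of rational maps which is closed under passage to factors.

An open subset is \emph{big} if its complement has codimension at least two. We identify prime divisors with their valuations. Let $X$ be smooth and quasi-projective of dimension $d$, let $\overline X$ be a smooth projective compactification, and let $H$ be a very ample effective divisor on $\overline X$. The prime divisors of $\overline X$ which miss $X$ are the \emph{boundary components}. Let $N(X)$ be the quotient of $N^1(\overline X)_\R$ by their span. We freely replace $X$ by a big open subset and $\overline X$ by a blow-up; this does not change $N(X)$.

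If $f:X\dra X$ is dominant, we call $(X,f)$ \emph{admissible} when the following hold.
\begin{itemize}
\item[(A1)] A divisorial valuation $v$ is a prime divisor of $X$ if and only if $f(v)$ is one.
\item[(A2)] There is a linear form $\delta$ on $N(X)$ with $\delta\cdot P\geq H^{d-1}\cdot\overline P$ for all prime divisors $P$ of $X$.
\end{itemize}
Any fixed curve class on $\overline X$ is bounded on effective divisors by a multiple of $H^{d-1}$. So (A2) does not depend on $H$, and it persists on blow-ups.

By (A1), the normalization of $X$ in the field extension given by $f$ has the same prime divisors as $X$. Hence $f$ restricts to a finite surjection between two big open subsets. Thus $f^*$ and $f_*$ act on divisors, on $N(X)$, and on the lattice $N(X)_\Z$ of classes of divisors, with $f_*f^*=\deg f$.

Let $\cE(X)\subset N(X)$ be the closed cone generated by the prime divisors of $X$. By (A2) it contains no line, and $\delta$ is positive on its nonzero elements. Its interior is the image of the big cone of $\overline X$, and we call such classes \emph{big}. The dual cone $\cM(X)$ consists of movable curve classes on $\overline X$ \cite{BDPP} which kill the boundary. The map $f^*$ is an automorphism of $\cE(X)$. For $\alpha\in\cM(X)$ we write $f_*\alpha=\alpha\circ f^*$.

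\begin{lem}\label{lem:proper}
Let $f$ be a surjective self-morphism of a normal proper variety $X_0$. Let $\overline X\to X_0$ be a resolution with $\overline X$ projective, and let $X$ be the locus where it is an isomorphism. Then $(X,f)$ is admissible. In particular $f$ contracts no divisor.
\end{lem}

\begin{proof}
Let $\mathcal K\subset N^1(\overline X)_\R$ be the closed cone generated by the non-exceptional prime divisors. Suppose that it contains $E^+-E^-$, where $E^\pm$ are effective, exceptional and without common component. If $E^+\neq0$, the negativity lemma \cite[3.6.2]{BCHM}, applied over an affine open subset of $X_0$, gives a family of complete curves covering a component of $E^+$ and having negative degree on $E^+$. These curves have nonnegative degree on $E^-$ and on $\mathcal K$, which is absurd. So $E^+=0$, and then $E^-=0$ because $-E^-$ is pseudoeffective. Thus the compact slice of $\mathcal K$ on which $H^{d-1}=1$ misses the span of the boundary. Separating the two gives (A2).

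Push-forward of Weil divisors on $X_0$ preserves algebraic equivalence, so it acts on $N(X)$. This action is surjective, hence injective, and by (A2) no divisor is contracted. Conversely, $f$ is finite over the generic point of every divisor. This gives (A1).
\end{proof}

A \emph{factor} of $(X,f)$ is given by a subfield of $\C(X)$ which is algebraically closed in $\C(X)$, contains $\C$, and is stable under $f^*$. A prime divisor is \emph{horizontal} if it is trivial on this subfield and \emph{vertical} otherwise.

\begin{lem}\label{lem:factor}
A factor of an admissible pair has an admissible model $(W,g)$ whose prime divisors are the restrictions of the vertical prime divisors of $X$. If $\pi:X\dra W$ is the projection, then $\pi^*:N(W)\to N(X)$ is defined, $f^*\pi^*=\pi^*g^*$, and a multiple of $\delta\circ\pi^*$ satisfies (A2) on $W$.
\end{lem}

\begin{proof}
Choose a smooth projective model $\overline W$. Only finitely many vertical prime divisors of $X$ fail to dominate a divisor of $\overline W$, and after blowing up there are none. Let $W$ be the complement of the finitely many prime divisors of $\overline W$ which are not so dominated. We may assume that $\pi:\overline X\to\overline W$ is a morphism. The boundary of $W$ pulls back into the boundary of $X$, so $\pi^*$ is defined.

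Clearly $g$ takes prime divisors of $W$ to prime divisors of $W$. Conversely, suppose that $g(v)$ is the restriction of a prime divisor $P$ of $X$. The fields $\C(W)$ and $f^*\C(X)$ are linearly disjoint over $f^*\C(W)$, so $v$ and $P$ have a common extension to $\C(X)$. By (A1) this extension is a prime divisor of $X$, and it restricts to $v$. This gives (A1) for $W$, and the formula $f^*\pi^*=\pi^*g^*$ follows.

Let $A$ be ample on $\overline W$, let $w=\dim W$ and $r=d-w$, and let $F$ be a general fibre. The number $\delta\cdot\pi^*Q$ is positive for every prime divisor $Q$ of $W$. For all but finitely many $Q$ no boundary component dominates $Q$, and then
\[ \delta\cdot\pi^*Q\geq c\,H^r\cdot\pi^*(A^{w-1}\cdot\overline Q)=c\,(H^r\cdot F)(A^{w-1}\cdot\overline Q) \]
with $c>0$ fixed, because $H-\epsilon\pi^*A$ is ample for small $\epsilon$.
\end{proof}

Let $R$ be the ramification divisor of $f$ on $X$, so that $K_X=f^*K_X+R$. Let $\cP$ be the set of components of the divisors $f^{n*}R$, $n\geq0$. Call $(X,f)$ \emph{minimal} if $\deg f>1$ and every factor of smaller dimension of every iterate has degree one.

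\begin{prop}\label{prop:ram}
If $(X,f)$ is admissible and minimal and $\cP$ is infinite, then $f$ has large topological degree.
\end{prop}

\begin{prop}\label{prop:et}
Let $(X,f)$ be admissible, with $\deg f>1$ and $\cP$ finite. Assume that no iterate of $f$ fixes a nonconstant function. Then there are a finite \'etale cover $U'$ of an open subset of $X$, a rational self-map $f'$ of $U'$ lifting $f$, and a nonconstant $\psi:U'\to Z$ with $\psi f'=g\psi$, where $(Z,g)$ is as in Theorem \ref{thm:str}(b).
\end{prop}

These propositions imply Theorem \ref{thm:str}. Normalize the given variety $X_0$. Among the factors of degree greater than one of iterates of $f$, choose one of least dimension. By Lemmas \ref{lem:proper} and \ref{lem:factor} it has a minimal admissible model $X$, to which one of the propositions applies. In the second case $\C(X_0)\otimes_{\C(X)}\C(U')$ is a field, on which the iterate of $f$ and $f'$ act together. We take $X'$ to be the normalization of $X_0$ in this field.

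\section{Ramified maps}

In this section we prove Proposition \ref{prop:ram}. Eigenvectors in positive cones are a familiar tool here; see \cite{Xie}. We shall use them to define slopes of the tangent sheaf.

For a nonzero movable class $\alpha$, torsion-free sheaves on $\overline X$ have Harder--Narasimhan filtrations, and the extremal slopes are additive under reflexive tensor products \cite{GKP}. A foliation whose minimal slope is positive has algebraic leaves \cite[Theorem 1.1]{CP}. If $\alpha\in\cM(X)$, all degrees can be computed on any big open subset of $X$. The count of jets in the next proof is of the kind used in \cite{BM,CP}.

\begin{lem}\label{lem:fol}
Let $(X,f)$ be admissible and let $\alpha\in\cM(X)$ satisfy $f_*\alpha=\mu\alpha$, with $\mu\geq1$ and $\alpha\cdot R>0$. Then $\mu>1$, and there is a factor $\pi:X\dra W$, with general fibre $F$ of dimension $r>0$, which has the following properties.

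(i) There is a constant $c$ such that $M^r\cdot F\leq c\,(\alpha\cdot M)^r$ for all nef classes $M$ on all smooth projective models above $\overline X$.

(ii) The integer $b=\deg f/\deg g$ equals $\mu^r$.

(iii) Let $H_n$ be the pull-back of $H$ by $f^n$ on a model which resolves $f^n$. Then $H_n^r\cdot F=\mu^{nr}H^r\cdot F$ and $H_n^{r-1}\cdot H\cdot F=O(\mu^{n(r-1)})$.
\end{lem}

\begin{proof}
We have $(1-\mu)\,\alpha\cdot K_X=\alpha\cdot R>0$. So $\mu>1$ and the tangent sheaf $T$ has positive degree. Let $\cF\neq0$ be the part of its Harder--Narasimhan filtration with positive slopes, and let $c_0>0$ be the minimal slope of $\cF$. All slopes of $\mathcal Q=T/\cF$ are nonpositive, so the bracket $\bigwedge^2\cF\to\mathcal Q$ vanishes. Thus $\cF$ is a foliation, and its leaves are algebraic. Let $\C(W)$ be its field of first integrals.

Suppose that the map $\cF\to f^*\mathcal Q$ induced by $df$ is nonzero. Its image has some rank $k>0$ and determinant $\cO(D)$ with $\alpha\cdot D>0$. The product of the conjugates of $\cO(D)\to f^*\bigwedge^k\mathcal Q$ is a nonzero map
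\[ \cO(f_*D)\to\Sym^{\deg f}\textstyle\bigwedge^k\mathcal Q \]
on a big open subset. This is impossible, because $\alpha\cdot f_*D=\mu^{-1}(\deg f)\,\alpha\cdot D>0$. Hence $f$ preserves $\cF$, and $W$ is a factor.

For (i) we may assume that $M$ is an ample $\Q$-divisor. Let $m$ be large and divisible. On a big open subset, the sheaf of $k$-jets along the leaves of sections of $mM$ has a filtration with quotients $\Sym^j\cF^*\otimes\cO(mM)$. Let $\mathcal I$ be the subsheaf generated by the jets of the global sections of $mM$ on the projective model. For large $k$, its rank $\rho$ is the dimension of the space of restrictions of these sections to a general fibre. So
\[ \rho\geq(M^r\cdot F)\,m^r/r!-o(m^r). \]
The induced filtration of $\mathcal I$ has quotients of rank $\rho_j\leq\binom{j+r-1}{r-1}$ and slope at most $m\,\alpha\cdot M-jc_0$. Since $\mathcal I$ is globally generated its degree is nonnegative, so $c_0\sum j\rho_j\leq\rho\,m\,\alpha\cdot M$. At least half of the rank therefore comes from indices $j\leq J=\lfloor2m\,\alpha\cdot M/c_0\rfloor$, and $\rho\leq2\binom{J+r}{r}$. Letting $m\to\infty$ gives (i).

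The map $f^n$ has degree $b^n$ between general fibres, so $H_n^r\cdot F=b^nH^r\cdot F$. Also $\alpha\cdot H_n=\mu^n\alpha\cdot H$. Thus (i) gives $b\leq\mu^r$.

For the opposite inequality, choose a smooth projective model of the target of $f^n$ so high that its normalization $Y$ in the Galois closure of $f^n$ maps to the source $\overline X$ by a morphism. This morphism has $(\deg f)^n$ conjugates $\sigma$. The average of the $\sigma^*H$ is the pull-back of a nef class $M$ on the target, namely the norm of $H$ divided by $(\deg f)^n$. Its image in $N(X)$ is $(f^{n*})^{-1}H$, so $\alpha\cdot M=\mu^{-n}\alpha\cdot H$. Let $\widetilde F\subset Y$ be a component of the preimage of $F$, of degree $a$ over $F$. Each $\sigma$ maps $\widetilde F$ onto a general fibre with degree $a/b^n$. By the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}, $M^r\cdot F\geq b^{-n}H^r\cdot F$. Now (i) gives $b\geq\mu^r$.

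This proves (ii) and the first part of (iii). For the second part, apply (i) to $H_n+\mu^nH$.
\end{proof}

\begin{lem}\label{lem:lift}
In the situation of Lemma \ref{lem:fol}, suppose that $w=\dim W>0$ and $\alpha\circ\pi^*=0$. Then every $\beta_0\in\cM(W)$ equals $\beta\circ\pi^*$ for some $\beta\in\cM(X)$.
\end{lem}

\begin{proof}
We claim that $\beta_0\cdot M$ is bounded below on the set of $\Q$-divisors $M$ on $\overline W$ for which $H+\pi^*M$ is $\Q$-linearly equivalent on $X$ to an effective divisor.

Grant this. Then $\beta_0\cdot M\geq-c$ for all $M\in N(W)$ with $H+\pi^*M\in\cE(X)$, for some $c$. The form $\alpha$ is positive on $H$ and kills $\pi^*N(W)$. It follows that $tH+\pi^*M\mapsto ct+\beta_0\cdot M$ is a well defined linear form on $\R H+\pi^*N(W)$, nonnegative on the intersection of this subspace with $\cE(X)$. Since $H$ is interior to $\cE(X)$, the form extends to an element of $\cM(X)$ by the Hahn--Banach theorem.

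To prove the claim, let
\[ D=\operatorname{div}(u)+m(H+\pi^*M) \]
be a divisor on $\overline X$ which is effective on $X$. We bound its negative coefficients. All implied constants are independent of $M$, $m$ and $u$.

Let $\Pi$ be the polar divisor of $u$ on a model where $u$ is a morphism to $\mathbf P^1$; it is nef. Its horizontal part on $X$ is at most $mH$, and $\alpha$ kills the vertical prime divisors of $X$. So $\alpha\cdot\Pi\leq m\,\alpha\cdot H$. Lemma \ref{lem:fol}(i), applied to $\Pi+mH$, gives $\Pi\cdot H^{r-1}\cdot F=O(m)$. Hence the horizontal coefficients of $D$ are at least $-O(m)$.

Next fix a prime divisor $Q$ of $W$. Let $P_i$ be the components of $\pi^*Q$ on $\overline X$ which dominate $Q$, with multiplicities $n_i$, and let $n_ia_i$ be their coefficients in $D$. Let $A$ be very ample on $\overline W$ and put
\[ \langle D_1,D_2\rangle=D_1\cdot D_2\cdot H^{r-1}\cdot\pi^*A^{w-1},\qquad w_{ij}=n_in_j\langle P_i,P_j\rangle. \]
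The pairing with $P_j$ kills pull-backs from $\overline W$ and all vertical prime divisors other than the $P_i$. It is nonnegative on horizontal prime divisors. From $\langle D,P_j\rangle=m\langle H,P_j\rangle$ and the horizontal bound we get $\sum_iw_{ij}a_i\leq O(m)$ for all $j$. The rows of the symmetric matrix $(w_{ij})$ sum to zero, so these quantities sum to zero, and each is $O(m)$ in absolute value. As $\pi$ has connected fibres, the kernel of the matrix consists of the constant vectors (Zariski's lemma). Thus $a_i-a_j=O(m)$. Some $P_i$ is a divisor of $X$ and has $a_i\geq0$. So all the $a_i$ are at least $-O(m)$.

The remaining boundary components $E$ map to the boundary of $W$ or to codimension at least two, so they have $\beta_0\cdot\pi_*(H^r\cdot E)=0$. There are only finitely many boundary components, and we conclude that
\[ -O(m)\leq\beta_0\cdot\pi_*(H^r\cdot D)=m\,\beta_0\cdot\pi_*(H^{r+1})+m\,(H^r\cdot F)\,\beta_0\cdot M. \]
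This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ram}]
We first show that the ramification divisor of some iterate is big. For this we use a fibration like the $f$-Iitaka fibration of \cite{MZ}. The divisors $f^{n*}R$ span a group of infinite rank. They are defined over one finitely generated field, over which the class group of $X$ is finitely generated. Hence some nonzero principal divisor is supported in $\cP$. The functions with divisor supported in $\cP$ generate a field whose algebraic closure in $\C(X)$ is a factor $(W,g)$. Some member of $\cP$ is vertical, and therefore so is some component $P_0$ of $R$.

Suppose that $\dim W<d$. Then $g$ is birational by minimality. For a vertical prime divisor $P$ let $m(P)$ be its ramification index over $W$, and let $e(P)$ be the ramification index of $f$ along $P$. Then $m(P)=e(P)\,m(f(P))$. Choose $P_i$ with $f(P_{i+1})=P_i$. All the $m(P_i)$ exceed $1$, and only finitely many prime divisors have this property. So $P_0$ is periodic. This gives $m(P_0)\geq e(P_0)m(P_0)$, which is absurd.

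Hence $\dim W=d$. So there are $d$ algebraically independent functions with divisors supported in the ramification divisor $\sum_{i<n}f^{i*}R$ of some iterate $f^n$, and this divisor is big. Replacing $f$ by $f^n$, we may assume that $R$ is big. Then $\alpha\cdot R>0$ for every nonzero $\alpha\in\cM(X)$.

Let $\lambda\geq1$ be the spectral radius of $f^*$ on $N(X)$. The Perron--Frobenius theorem for cones gives a nonzero $\alpha\in\cM(X)$ with $f_*\alpha=\lambda\alpha$. From now on let $(W,g)$ be the factor provided by Lemma \ref{lem:fol}. If $W$ is a point, then parts (ii) and (iii) of that lemma show that $f$ has large topological degree.

Suppose that $W$ is not a point. By minimality $g$ is birational, so $g^*$ is an automorphism of $N(W)_\Z$. Its spectral radius $\nu\geq1$ is an eigenvalue, with an eigenvector $\beta_0\in\cM(W)$, and so $\nu$ is an algebraic unit. Let $A$ be ample on $\overline W$. The form $\delta\circ\pi^*$ dominates a positive multiple of $\beta_0$ on $\cE(W)$, so
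\[ \nu^n=O(\delta\cdot\pi^*g^{n*}A)=O(\delta\cdot f^{n*}\pi^*A). \]
Thus $\nu\leq\lambda$. Since $\lambda^r$ is an integer greater than one, in fact $\nu<\lambda$. It follows that $\alpha\circ\pi^*=0$. By Lemma \ref{lem:lift}, the closed convex set
\[ \mathcal B=\{\beta\in\cM(X):\beta\circ\pi^*=\beta_0\} \]
is nonempty.

By Lemma \ref{lem:fol}(iii) and Siu's inequality, $H_n-2\nu^nH$ is big on the generic fibre of $\pi$ for some $n>0$. So $f^{n*}H-2\nu^nH+c\,\pi^*A$ is big for some $c$. The map $\tau(\beta)=\nu^n\beta\circ(f^{n*})^{-1}$ preserves $\mathcal B$, and pairing $\tau(\beta)$ with this big class gives
\[ 2\,\tau(\beta)\cdot H\leq\beta\cdot H+c\,\nu^{-n}\beta_0\cdot A. \]
Hence $\tau$ preserves the compact convex set $\{\beta\in\mathcal B:\beta\cdot H\leq t\}$ for large $t$, and it has a fixed point there. This is a nonzero $\beta\in\cM(X)$ with $f^n_*\beta=\nu^n\beta$. Lemma \ref{lem:fol}, applied to $f^n$ and $\beta$, shows that a power of $\nu$ is an integer greater than one. This is impossible for a unit.
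\end{proof}

\section{\'Etale maps}

We now prove Proposition \ref{prop:et}, and we keep its hypotheses throughout this section. Since $f$ is surjective on prime divisors and $f^{-1}(\cP)\subset\cP$, we have $f^{-1}(\cP)=\cP$, and $f$ permutes $\cP$. Every cycle of this permutation contains a component of $R$.

Let $U$ be the complement in $X$ of the members of $\cP$. Then $f$ restricts to a finite \'etale map between two big open subsets of $U$, and both have fundamental group $\pi_1(U)$. After a choice of path, $f$ therefore induces an injective endomorphism $\varphi$ of $\pi_1(U)$ whose image has index $\deg f$. The same holds for the profinite completion $G$ of $\pi_1(U)$.

The following decomposition is due to Reid \cite{Reid}. It has been applied to self-embeddings of discrete groups in \cite{vL,HLL}. As $G$ is topologically finitely generated, its fully invariant open subgroups form a basis at the identity. On each of the corresponding finite quotients, $\varphi^{n!}$ is eventually a fixed idempotent. So $\varphi^{n!}$ converges to an idempotent endomorphism $\varepsilon$, and
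\[ G=C\rtimes Q,\qquad C=\ker\varepsilon,\quad Q=\operatorname{im}\varepsilon. \]
Here $\varphi$ is an automorphism of $Q$, and $\varphi^n(x)\to1$ for all $x\in C$.

The direct limit of $G$ under $\varphi$ is $\widetilde C\rtimes Q$, where $\widetilde C$ is a totally disconnected locally compact group which contains $C$ as an open subgroup, and $\varphi$ is a contractive automorphism of $\widetilde C$. We use the structure theory of such groups due to Gl\"ockner and Willis \cite[Theorems A, B and 3.3]{GW}. It states that $\widetilde C$ is the direct product of its torsion subgroup and of finitely many unipotent algebraic groups $G_p$ over distinct fields $\Q_p$. The torsion subgroup has a finite series whose factors are restricted products $S^{(-\mathbf N)}\times S^{\mathbf N_0}$ with $S$ finite. In particular it is locally finite and has finite exponent.

\begin{lem}\label{lem:tors}
The group $C$ is not a torsion group.
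\end{lem}

\begin{proof}
Suppose that it is, and let $s$ be its exponent. Let $s_n$ be the exponent of the monodromy group of $f^n$, which is the image of $G$ in the group of permutations of $G/\varphi^n(G)$.

\emph{Step 1: $s_n^{1/n}\to1$.} Fix $j\geq1$. The continuous map $x\mapsto x^s$ sends $C$ to $1$. By compactness there is a fully invariant open subgroup $Q_j$ of $Q$ such that it sends $G_j=C\rtimes Q_j$ into $\varphi^j(G)$. Since $\varphi(Q_j)=Q_j$, we have $\varphi^j(G)\cap G_j=\varphi^j(G_j)$. By induction, $x^{s^k}\in\varphi^{jk}(G_j)$ for all $x\in G_j$. Hence $s_n$ divides $[G:G_j]\,s^{\lceil n/j\rceil}$. As $j$ is arbitrary, the assertion follows.

If $\cP$ is nonempty, the ramification indices of $f^n$ along its members grow exponentially, and they divide $s_n$. So $\cP$ is empty and $U=X$.

\emph{Step 2: $f^*$ is bijective on $N(X)_\Z$.} The map $f^*$ acts on $H^2(X,\Z)$, because this group does not change on passing to a big open subset. The space $N(X)_\Z\otimes\Q$ embeds equivariantly in $H^2(X,\Q)$. So if the assertion fails, there are a prime $p$ and a non-torsion class $\eta\in H^2(X,\Z_p)$ with $f^{n*}\eta\to0$. Each reduction of $\eta$ modulo $p^k$ then dies on a finite \'etale cover of $X$. By the Hochschild--Serre sequence, $\eta$ lies in the subgroup $H^2(G,\Z_p)$, and $\varepsilon^*\eta=0$. Thus $\eta$ defines a central extension $\widehat G$ of $G$ by $\Z_p$ which splits over $Q$. Write $\widehat G=\widehat C\rtimes Q$, where $\widehat C$ is the preimage of $C$.

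The map $\widehat C\to\Z_p$ given by $x\mapsto x^s$ is a homomorphism. Indeed, any two elements lie in the preimage of a finite subgroup of $C$, of order $a$ say. On this preimage $x\mapsto x^a$ is the transfer to $\Z_p$, hence a homomorphism, and $\Z_p$ is torsion free. Our homomorphism is invariant under conjugation, so it extends to $\widehat G$. It is multiplication by $s$ on $\Z_p$. Hence $s\eta=0$, a contradiction.

\emph{Step 3.} Choose $H$ so that $H+\theta$ is very ample for all $\theta\in\operatorname{Pic}^0(\overline X)$. Let $k\geq1$ kill the torsion of the quotient of the N\'eron--Severi group of $\overline X$ by the boundary. By Step 2, for each $n$ there is a divisor $B$ on $X$ which is a pull-back by $f^n$ and is linearly equivalent on $X$ to some $kH+\theta$. The sections of $B$ define a birational map.

Let $\mathbb F$ be the Galois closure of $\C(X)/f^{n*}\C(X)$, with group $\mathcal G$ of exponent $s_n$. Let $V\subset\mathbb F$ be spanned by the conjugates of a finite-dimensional space of sections of $B$ defining a birational map. Because $B$ is a pull-back, the elements of $V$ have poles bounded by $B$ at every valuation above a prime divisor of $X$.

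Let $Y$ be the normalization in $\mathbb F$ of the projective variety defined by $V$. The invertible sheaf $\mathcal L=V\cdot\cO_Y$ is ample and $\mathcal G$-linearized. Stabilizers act trivially on the fibres of $\mathcal L^{s_n}$, so this sheaf descends to an ample line bundle on $Y/\mathcal G$. Pull the latter back to the quotient of $Y$ with function field $\C(X)$. We obtain an ample line bundle of degree at least $(\deg f)^n$, and the sections of its $m$-th power are sections of $ms_nB$ on $X$. Therefore
\[ h^0(X,ms_nB)\geq(\deg f)^n\,m^d/d!-o(m^d). \]
On the other hand, by (A2) a nonzero section of $ms_nB$ vanishes at a given point of $X$ to order at most $\delta\cdot ms_nB=ms_nk\,\delta\cdot H$. Comparing the two bounds gives
\[ (\deg f)^n\leq(s_nk\,\delta\cdot H)^d. \]
For large $n$ this contradicts Step 1.
\end{proof}

The lemma will give us a linear representation of $\pi_1(U)$. To control it we use a theorem of Cadorel, Deng and Yamanoi \cite[Theorem E]{CDY}: if a smooth quasi-projective variety is special in the sense of Campana \cite{Cam}, then every complex linear representation of its fundamental group has virtually nilpotent image. The next lemma is a logarithmic form of an observation of Amerik and Campana \cite{AC}. Its proof follows the pattern of the finiteness theorem of Kobayashi and Ochiai \cite{KO}.

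\begin{lem}\label{lem:special}
The variety $U$ is special.
\end{lem}

\begin{proof}
Otherwise $U$ has a fibration of general type. Computing its orbifold base on a neat model \cite{Cam}, we obtain a dominant map $\chi:U\dra Y$ to a smooth projective variety of dimension $q>0$, and a $\Q$-divisor $\Delta$ on $Y$ with simple normal crossings and coefficients in $[0,1]$, with the following properties. The divisor $K_Y+\Delta$ is big. For divisible $m$, the sections of $m(K_Y+\Delta)$ pull back into the finite-dimensional space $V$ of logarithmic sections of $(\Omega_U^q)^{\otimes m}$. Choose such sections $\tau_i$ defining a birational map of $Y$, and put $\sigma_i=\chi^*\tau_i$.

The space $V$ does not change on passing to a big open subset, so $f^*$ acts on it invertibly. After replacing $f$ by an iterate, the Zariski closure $\mathbb G\subset GL(V)$ of the powers of $f^*$ is connected. For $t=f^{n*}$ we have $t\sigma_i=(\chi f^n)^*\tau_i$. By density, the ratios of the $t\sigma_i$ define a rational map $\mathbb G\times U\dra Y$, written $(t,x)\mapsto\chi_t(x)$, with $t\sigma_i=\chi_t^*\tau_i$ for general $t$.

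Let $S\subset\mathbb G$ be a subgroup isomorphic to $\mathbf G_a$ or $\mathbf G_m$, and let $t_0\in\mathbb G$ be general. Restricting to $t_0S\times U$ gives a dominant map $\mathbf P^1\times U\dra Y$. The pull-back of $\tau_i$ has at worst logarithmic poles along $\{a\}\times U$, for each $a\in\mathbf P^1\setminus S$. Its image among the relative forms over $\mathbf P^1$ is therefore regular along this divisor. So the morphism $S\to V$, $t\mapsto t_0t\sigma_i$, has no poles on $\mathbf P^1$ and is constant. Such subgroups $S$ generate the commutative linear group $\mathbb G$. Hence $f^*$ fixes the $\sigma_i$, and so fixes their ratios, which are not all constant. This contradicts our hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:et}]
By Lemma \ref{lem:tors}, some factor $G_p$ of $\widetilde C$ is nontrivial. Its abelianization $M$ is a nonzero finite-dimensional $\Q_p$-vector space, and the kernel of $\widetilde C\to M$ is preserved by all topological automorphisms. So $Q$ acts linearly on $M$, and we get a continuous representation
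\[ \rho:G=C\rtimes Q\to M\rtimes GL(M) \]
with $\rho(C)$ open in $M$. Embed $\Q_p$ in $\C$ as an abstract field. By Lemma \ref{lem:special} and \cite{CDY}, the group $\rho(\pi_1(U))$ is virtually nilpotent, and hence so is its closure $\rho(G)$.

Choose a fully invariant open subgroup $G'\subset G$ with $\rho(G')$ nilpotent. It is stable under $\varepsilon$, so $G'=C'\rtimes Q'$ with $C'$ open in $C$ and $Q'$ open in $Q$. Since $\rho(C')$ spans $M$, the group $Q'$ acts unipotently on $M$, and so fixes a nonzero linear form. This gives a nonzero continuous homomorphism $\xi:G'\to\Q_p$ which is trivial on $Q'$. Thus $\xi\circ\varphi^{n!}\to\xi\circ\varepsilon=0$.

Let $U'\to U$ be the cover defined by $G'$. As $\varphi(G')\subset G'$, the map $f$ lifts to a map $f'$ defined on a big open subset of $U'$. The action of $f'$ on $H_1(U',\Z)/\text{torsion}$ has finite cokernel, because $\varphi$ is open. It is not surjective, because of $\xi$.

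Let $a:U'\to J$ be the quasi-Albanese map, so that $J$ is semiabelian and $H_1(J,\Z)=H_1(U',\Z)/\text{torsion}$. The map $af'$ extends to all of $U'$. Hence $af'=g_1a$, where $g_1$ is a translate of an isogeny $g_0$ of degree greater than one. Consider the characteristic polynomial of $g_0$ on $H_1(J,\Z)$. Let $P$ be the product, with multiplicities, of its irreducible factors whose constant term is not $\pm1$. Then $P$ is nonconstant, and none of its roots is zero or a unit.

The quotient $Z=J/P(g_0)J$ is nonzero, and $P$ kills the endomorphism $g$ induced on it by $g_0$. If $Z$ is not a torus, replace it by its maximal abelian quotient. Since $g-1$ is surjective, the map induced by $g_1$ has a fixed point, which we take as the origin. The composite $\psi:U'\to Z$ then satisfies $\psi f'=g\psi$. It is nonconstant, being surjective on $H_1(\,\cdot\,,\Q)$.
\end{proof}

This completes the proofs of Theorems \ref{thm:main} and \ref{thm:str}.

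Properness was used both in Lemma \ref{lem:padic} and in Lemma \ref{lem:proper}. It is natural to ask whether it is needed.

\begin{ques}
Does Theorem \ref{thm:main} hold for finite self-morphisms of arbitrary varieties?
\end{ques}

A positive answer for the single map $(c,z)\mapsto(c,z^2+c)$ of the affine plane would bound the periods of rational periodic points of quadratic polynomials uniformly in $c$. Our proof also depends on characteristic zero at several points, which leaves the following open.

\begin{ques}
Does Theorem \ref{thm:main} hold over finitely generated fields of positive characteristic?
\end{ques}

\end{document}
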